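\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\def\qed{\hfill \rule{4pt}{7pt}}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\title{\bf On Kempe Changes and the Goldberg-Seymour Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a multigraph whose edges are properly colored with $k>\Delta(G)$ colors. We prove that Kempe changes can make two given vertices miss a common color if and only if no odd set $U$ containing both spans $k(|U|-1)/2$ edges. This yields a common generalization of the Goldberg-Seymour theorem and Fournier's theorem. In particular, if one edge covers all vertices of maximum degree, then the chromatic index is exactly the fractional chromatic index rounded up, and Vizing's interchange problem has a positive answer. The proof does not assume the Goldberg-Seymour theorem, so it also gives a short self-contained proof of that result.
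\end{abstract}

\section{Introduction}

Multigraphs in this note are finite and loopless, and a {\em $k$-coloring} is a proper edge-coloring with colors $1,\ldots,k$. Let $G=(V,E)$ be a multigraph with chromatic index $\chi'(G)$ and maximum degree $\Delta(G)$. Call $U\subseteq V$ an {\em odd set} if $|U|\ge 3$ is odd, and write $E(U)$ for the set of edges spanned by $U$. The {\em density} of $G$ is
\[\Gamma(G)=\max\Big\{\frac{2|E(U)|}{|U|-1}:\ U \mbox{ is an odd set}\Big\},\]
and $\max\{\Delta(G),\Gamma(G)\}$ is the fractional chromatic index, a lower bound for $\chi'(G)$. Goldberg \cite{G} and Seymour \cite{Se} conjectured that
\[\chi'(G)\le \max\{\Delta(G)+1,\lceil\Gamma(G)\rceil\}.\]
This was proved by Chen, Jing, and Zang \cite{CJZ}; algorithmic versions are given by Jing \cite{J} and by Chen, Hao, Yu, and Zang \cite{CHYZ}. Other integer rounding results rest on it, such as the bound of Cao, Chen, Ding, Jing, and Zang \cite{CCDJZ} on the number of disjoint edge covers.

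The question left open by the Goldberg-Seymour theorem is when $\Delta(G)+1$ can be replaced by $\Delta(G)$. Some restriction on the vertices of maximum degree is needed, as the Petersen graph minus a vertex shows. For simple graphs, Fournier \cite{F} showed that it suffices that these vertices induce a forest. Extensions of his theorem to multigraphs (see \cite{MP}) allow extra colors according to the edge multiplicities. On the other side, the proofs in \cite{CJZ,J,CHYZ} assume that every degree, counted together with the edge to be colored, is less than the number of colors.

Vizing \cite{V} asked in 1965 whether every edge-coloring of a multigraph can be turned into an optimal one by {\em Kempe changes}, that is, by repeatedly switching two colors on a component of the subgraph they form. Narboni \cite{N} gave a positive answer for simple graphs, and McDonald, Mohar, and Scheide \cite{MMS} gave one for multigraphs with $\Delta(G)\le 3$.

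Our main theorem bears on both questions. It determines exactly when Kempe changes can make room for a new edge, with no slack required at the ends of that edge.

\begin{theorem}\label{main}
Let $G$ be a multigraph, let $k\ge\Delta(G)+1$, let $\varphi$ be a $k$-coloring of $G$, and let $x,y$ be distinct vertices. Then exactly one of the following holds:

{\rm (i)} Kempe changes transform $\varphi$ into a $k$-coloring in which $x$ and $y$ miss a common color;

{\rm (ii)} some odd set $U$ containing $x$ and $y$ satisfies $|E(U)|=k(|U|-1)/2$.
\end{theorem}

\begin{theorem}\label{exact}
Let $G$ be a multigraph and let $k\ge\max\{\Delta(G),\Gamma(G)\}$ be an integer. Suppose that the vertices of degree $k$ span no cycle of length at least three, and that those among them that are incident with parallel edges are pairwise adjacent. Then $\chi'(G)\le k$.
\end{theorem}

\begin{theorem}\label{viz}
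Let $G$ be a multigraph with an edge $e$ such that $\Delta(G-e)<\chi'(G)$. Then Kempe changes transform every edge-coloring of $G$ into one that uses $\chi'(G)$ colors.
\end{theorem}

{\bf Remark}. Theorem \ref{exact} is the Goldberg-Seymour theorem if $k>\Delta(G)$, and is Fournier's theorem (with a redundant density hypothesis) if $G$ is simple. It gives $\chi'(G)\le\max\{\Delta(G-e)+1,\lceil\Gamma(G)\rceil\}$ for every edge $e$. Theorem \ref{viz} covers all multigraphs with $\chi'(G)>\Delta(G)$, a case implicit in the algorithm of \cite{CHYZ}, and also those with $\chi'(G)=\Delta(G)$ in which one edge covers the vertices of maximum degree. These results do not settle either question in full. We were unable to remove the hypothesis on parallel edges from Theorem \ref{exact}, or to solve Vizing's problem for the remaining multigraphs.

\vskip 2mm
The proof builds on several earlier ideas. The trees below, and the reduction of a tree to a path, go back to Kierstead \cite{K} and Tashkinov \cite{T}. The use of interchangeable colors and of two reserved colors for each connecting color comes from \cite{CJ,CJZ}. Extension along ears is from Asplund and McDonald \cite{AM} and \cite{J,CHYZ}, and the three recolorings in Lemma \ref{two} appear in \cite{CHYZ}. What we add is the two-path statement of that lemma, which controls exits and ears simultaneously, the dichotomy at the last boundary edge in Section 4, and the treatment of vertices $x,y$ that miss only one color each.

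We need some notation. For a coloring $\varphi$ and $X\subseteq V$, let $M_\varphi(X)$ be the set of colors missing at some vertex of $X$; the subscript is omitted when it is clear. Let $\partial X$ be the set of edges with exactly one end in $X$. The set $X$ is {\em elementary} if no two of its vertices miss a common color, and {\em closed} if no color of $M(X)$ occurs on $\partial X$. The {\em closure} of $X$ is the smallest closed set containing it.

An $(\alpha,\beta)$-{\em chain} is a component of the spanning subgraph formed by the edges colored $\alpha$ or $\beta$. It is an $(\alpha,\beta)$-{\em path} if it is not a cycle; a single vertex counts as both ends of its path. To {\em recolor} a chain is to make the Kempe change on it. To {\em interchange $\alpha$ and $\beta$ outside $X$} is to recolor all $(\alpha,\beta)$-chains disjoint from $X$. We call $X$ {\em sealed} if it is elementary and, for all $\alpha\in M(X)$ and $\beta\ne\alpha$, only one $(\alpha,\beta)$-path meets $X$. This path has an end in $X$, and has both ends in $X$ if $\beta\in M(X)$.

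Theorem \ref{main} is proved in Sections 2--4, where we assume $k\ge\Delta(G)+1$, so that every vertex misses a color. The other two theorems are deduced in Section 5.

\section{Elementary Trees}

A {\em stage} $(U,Y,D,Z,\C)$ consists of disjoint vertex sets $U$ and $Y$, with union $B$, color sets $D$ and $Z$, and a nonempty family $\C$ of $k$-colorings, subject to the following conditions.

\begin{itemize}
\item[(S1)] Under every member of $\C$, the set $B$ is elementary and $U$ is sealed. Each vertex of $U$ misses the same colors under all members of $\C$. Moreover, $D\cap M(U)=\emptyset$, $Z\subseteq M(U)$, and $|Z|\le\min\{1,|Y|\}$.
\item[(S2)] $\C$ is closed under recoloring a chain that avoids $U$ and contains no edge of $E(B)$.
\item[(S3)] $\C$ is closed under recoloring an $(\alpha,\beta)$-path with no end in $U$, provided that $\alpha,\beta\notin D\cup Z$ or that $\alpha\in M(U)-Z$.
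\item[(S4)] Either $|M(U)|\ge 2|D|+3$, or $U=D=\emptyset$ and $|M(B)|\ge 3$.
\end{itemize}

Assign to each $\delta\in D$ two colors of $M(U)-Z$, called its {\em gates}, so that all gates are distinct. A color is {\em usable} at $X\supseteq B$ if it lies in $M(X)$ and is not a gate of a color in $D-M(X)$. A {\em tree} is a sequence $B=T_0\subset T_1\subset\cdots\subset T_m$, where $T_i=T_{i-1}\cup\{y_i\}$ and $y_i$ is joined to a {\em parent} in $T_{i-1}$ by a specified edge $e_i$ whose color is usable at $T_{i-1}$. We identify the tree with $T_m$. It is {\em full} if no color usable at $T_m$ occurs on $\partial T_m$. Every tree extends to a full one.

\begin{lemma}\label{tree}
In a stage, every tree under a coloring in $\C$ is elementary.
\end{lemma}

{\bf Proof}. Fix $\varphi\in\C$ and a tree $T_0\subset\cdots\subset T_m$. Let $\C_j$ consist of the members of $\C$ that agree with $\varphi$ on $e_1,\ldots,e_j$ and on the missing colors of each vertex of $T_j$. A {\em tail} of $T_j$ is any continuation $T_j\subset T_{j+1}\subset\cdots\subset T_n$ to a tree (not necessarily the fixed one) in which $y_i$ is the parent of $y_{i+1}$ for $j<i<n$. Call $T_j$ {\em safe} if, under every member of $\C_j$, every tail gives an elementary tree. It suffices to prove by induction on $j$ that $T_j$ is safe.

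Assume the contrary, and take a coloring in $\C_j$ and a non-elementary tail with $n$ minimum. By (S1) and induction, $n>j$. So $T_{n-1}$ is elementary, and $y_n$ misses a color of $M(T_{n-1})$. If $y_n$ misses $\alpha$, the {\em move} $\alpha\to\beta$ recolors the $(\alpha,\beta)$-path starting at $y_n$; the move $\alpha\to\alpha$ does nothing. Each move below keeps the coloring in $\C_j$, keeps $T_n$ a tree, and preserves the missing colors at the vertices of $T_{n-1}$.

Put $T_{-1}=U$. Call a color {\em old} if $j\ge1$ and it is usable at $T_{j-1}$, or if $j=0$ and it lies in $M(U)$ and is usable at $T_0$.

(1) If $\alpha,\beta$ are old, then every $(\alpha,\beta)$-path meeting $T_{j-1}$ has both ends in $T_{j-1}$.

For $j=0$ this holds because $U$ is sealed. For $j\ge1$, the final segment of a path ending outside $T_{j-1}$ would be a non-elementary tail of $T_{j-1}$. This proves (1). By (S2) or (S3), we may therefore move between any two old colors, and the recolored path avoids $T_{j-1}$.

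(2) Let $j\le i<n$, and let $\alpha,\beta\in M(T_i)$ occur on none of $e_1,\ldots,e_i$. Suppose that $\alpha,\beta\notin D\cup Z$, or that one is a gate of the other. Then the vertices of $T_i$ missing $\alpha$ and $\beta$ are the ends of one $(\alpha,\beta)$-path.

If both vertices are in $U$, this holds because $U$ is sealed. Otherwise let $u\notin U$ be the later one, and suppose that the path from $u$ does not end at the other. Its second end is then outside $T_{n-1}$, so we may recolor it by (S3). The first $T_l$ $(l\ge0)$ containing $u$ remains a tree and becomes non-elementary. This contradicts (S1) if $l=0$, the safety of $T_{l-1}$ if $1\le l\le j$, and the choice of $n$ if $l>j$. So (2) holds.

Call a color {\em spare at $i$} if it is usable at $T_i$, lies outside $D\cup Z$, and occurs on none of $e_1,\ldots,e_i$. By (2), for $j\le i<n$ we may move between two colors spare at $i$. If $\delta\in D$ first becomes missing in $T_i$, its gates are spare at $i$, and we may also move between $\delta$ and either gate. In each case the recolored path avoids the vertices of $T_{n-1}$ that miss one of its two colors.

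By (S1) and (S4), at least three colors are spare at $0$; if $Z\ne\emptyset$, a vertex of $Y$ makes up for it. Up to index $n-1$ this number never decreases, since $e_i$ takes at most one spare color, while $y_i$ supplies a new one or releases two gates. Consequently, unless $j=0$ and $U=\emptyset$,

(3) at least two old colors are spare at $j$.

(For $j=0$ this is immediate from (S4).) Next we show that

(4) moves can make $y_n$ miss a color that is spare at some $i$ with $j\le i<n$.

Let $y_n$ miss $\alpha\in M(T_{n-1})$. If $\alpha$ is old, move to an old color spare at $j$. If $\alpha$ is not usable at $T_{n-1}$, it is a gate occurring on no $e_i$. By (2) we may then move to a color spare at $n-1$ other than that of $e_n$, and no $e_i$ is affected. In the remaining case $\alpha$ first becomes usable at some $T_i$ with $i\ge j$. Then $\alpha$ is spare at $i$, or $\alpha\in D$ and we move to one of its gates. Thus (4) holds.

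Now let $y_n$ miss a color $\alpha$ spare at $i$, where $j\le i<n$, and let $z$ be the parent of $y_{i+1}$. We propose to show that

(5) $i+1<n$, and moves can make $y_n$ miss a color spare at $i+1$.

Repeated use of (5) gives the desired contradiction. For its second assertion we may assume that $e_{i+1}$ has color $\alpha$, and we need only reach a color spare at $i$ that differs from the current color of $e_{i+1}$.

{\bf Case 1.} $i\ge1$ and $z=y_i$, or $i=0$ and $z\in Y$.

Let $\gamma\in M(z)$. Suppose $i+1=n$. Move to $\gamma$, through a gate if $\gamma\in D$, and give $e_n$ the color $\gamma$, as (S2) permits. Now $z$ misses the previous color of $e_n$, which is also missing elsewhere in $T_{n-1}$. This is contradictory as in the proof of (2). So $i+1<n$.

If $\gamma\notin D$, the move $\alpha\to\gamma$ avoids $z$ and proves (5). If $\gamma\in D$ has gates $g,h$, first move $\alpha\to g$. If $e_{i+1}$ now has color $g$, continue with $g\to\gamma\to h$. These two moves avoid $z$, so (5) follows.

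{\bf Case 2.} $i=j$ and $z\in T_{j-1}$.

If $j+1<n$, take two colors $\beta,\beta'$ as in (3) and move $\alpha\to\beta$. If $e_{j+1}$ now has color $\beta$, move $\beta\to\beta'$, which avoids $z$ by (1). Then (5) holds.

Suppose $j+1=n$. By (1), it is impossible that $y_n$ misses an old color while $e_n$ has an old color. A color of $e_n$ that is not old first becomes usable at $T_j$. If it is some $\delta\in D$, with gates $g,h$, then the moves $\alpha\to g\to\delta\to h$ give $e_n$ the color $g$. So we may assume that $y_n$ misses a color spare at $j$, and that the color $\varepsilon$ of $e_n$ is old or spare at $j$. Name the colors in (3) so that $\beta\ne\varepsilon$, and move to $\beta$. Then $\varepsilon$ is not old. After $\beta\to\varepsilon\to\beta'$, the edge $e_n$ has color $\beta$ and $y_n$ misses $\beta'$, a contradiction. \qed

\vskip 2mm
The next lemma is needed when we start with just two missing colors.

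\begin{lemma}\label{start}
Let $\K$ be a family of $k$-colorings closed under Kempe changes, under each of which $\{x,y\}$ is elementary. Let $\varphi\in\K$ satisfy $M(x)=\{a\}$ and $M(y)=\{b\}$. If the $(a,b)$-path from $x$ has more than three vertices, then the closure of $\{x,y\}$ under $\varphi$ is elementary.
\end{lemma}

{\bf Proof}. This path ends at $y$, for otherwise recoloring it makes $x$ miss $b$. It has an odd number of vertices, so we can write it as $x,y_1,y_3,\ldots,y_2,y$. Follow the proof of Lemma \ref{tree} with $U=D=Z=\emptyset$, $Y=\{x,y\}$ and $\C=\K$, for a full tree that begins with $e_1=xy_1$, $e_2=yy_2$, $e_3=y_1y_3$. These edges have colors $b,a,a$.

The assumption $|M(B)|\ge3$ was used there only to obtain (3). Here (3) holds for $j=3$, by the colors missing at $y_1$ and $y_2$, and for $j>3$, since three colors are spare at $3$. For $j=0$ it is not needed. For $j=1,2$ one old color is spare at $j$, which is enough for (4). So it remains to prove (5) in Case 2 for $j=1,2$.

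{\bf Case 1.} $j=1$.

Move to the spare color $a$. First consider tails with $z=x$. The first edge of the tail has a color $\gamma\in M(y_1)$, so $a$ is spare at $2$. Also $n>2$, for otherwise the $(a,\gamma)$-path from $x$ ends at $y_n$, contrary to (2). Thus all tails starting at $x$ are elementary.

It follows that, for each $\gamma\in M(y_1)$, the $(b,\gamma)$-path from $y_1$ ends at $y$. Indeed, it begins with $e_1$, and otherwise its remainder is a non-elementary tail starting at $x$. Now let $z=y$, and move $a\to b$, which avoids $x$ and $y$ by (1). If $n=2$, then $e_n$ has a color $\gamma\in M(y_1)$ and the $(b,\gamma)$-path from $y$ ends at $y_n$, a contradiction. If $n>2$, both moves $b\to a$ and $b\to\gamma$ avoid $x$ and $y$, and one of them gives (5).

{\bf Case 2.} $j=2$.

By symmetry, the tree on $\{x,y,y_2\}$ with edge $yy_2$ is safe, as is $T_1$. So (1) holds for each of these two sets and its missing colors. Let $\gamma\in M(y_1)$ and $\gamma'\in M(y_2)$, and move to $\gamma$. Suppose $n>3$. We are done unless the first edge of the tail has color $\gamma$. In that event $z\in\{x,y\}$, and the moves $\gamma\to a\to\gamma'$, which avoid $x$ and $y$, give (5).

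Suppose $n=3$. By (1), the color of $e_n$ lies in $M(y_2)$. By (2), $z\ne y_1$. After the move $\gamma\to a$, the edge $e_n$ is a non-elementary tail of $\{x,y,y_2\}$, a contradiction. \qed

\section{Exit Paths}

An $(\alpha,\beta)$-{\em exit} of $T\subseteq V$ is a subpath of an $(\alpha,\beta)$-path that starts in $T$, has no other vertex in $T$, and ends at a vertex outside $T$ missing $\alpha$ or $\beta$. Suppose that $T$ is elementary, $\alpha\in M(T)$, and two $(\alpha,\beta)$-paths meet $T$. Counting their ends, we see that $T$ has at least two $(\alpha,\beta)$-exits.

For a tree $T$ and $v\in T$, let $T(v)$ be the first of the sets $T_0,T_1,\ldots$ that contains $v$. In the next lemma we also allow trees {\em without gates}, for which all missing colors are usable. A full tree without gates is the closure of $B$.

\begin{lemma}\label{two}
Suppose that $U,Y,\C$ satisfy {\rm (S2)} and that, for a fixed choice of gates or without gates, every tree under every member of $\C$ is elementary. Let $T$ be a full tree under $\varphi\in\C$, let $v\in T-U$, and let $\beta\notin M(T)$. Let $A\subseteq M(T(v))$ contain no gate and satisfy $M(v)\not\subseteq A$. Suppose that $T$ has a $(\gamma,\beta)$-exit $P$ starting at $v$, where $\gamma\in A$.

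Then there are no two edge-disjoint paths $W_1,W_2$ that start in $T(v)$, use only colors of $A\cup\{\beta\}$, and end at distinct vertices $w_1,w_2\notin T$, each missing a color of $A\cup\{\beta\}$.
\end{lemma}

{\bf Proof}. Take a counterexample with $|T(v)|$ maximum, and let $\beta'\in M(v)-A$. Since $v\notin U$, the color $\beta'$ is not a gate. So neither $\gamma$ nor $\beta'$ occurs on $\partial T$. We perform three operations, each permitted by (S2).

First interchange $\gamma$ and $\beta'$ outside $T$. Now $P$ is a whole $(\beta',\beta)$-chain. Next recolor $P$. Then $v$ misses $\beta$ instead of $\beta'$, and the first edge $f$ of $P$ is the only edge of $\partial T$ colored $\gamma$ or $\beta'$. Let $Q$ be the $(\gamma,\beta')$-exit of $T$ beginning with $f$. Finally interchange $\gamma$ and $\beta'$ outside $T$ again, which leaves $Q$ unchanged. We work with the resulting coloring.

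The set $T(v)$ is still a tree, and $A'=A\cup\{\beta\}$ is a subset of $M(T(v))$ containing no gate. Since the paths $W_i$ originally had no edge of color $\beta'$, we obtain the following.

(1) The edges of $W_1$ and $W_2$ have colors in $A'\cup\{\beta'\}$, and those of color $\beta'$ lie on $Q$. Each $w_i$ misses a color of $A'\cup\{\beta'\}$.

Extend $T(v)$ to a full tree $T'$. It is elementary, and no color of $A'$ occurs on $\partial T'$. Hence $w_i\in T'$ is possible only if $w_i$ misses $\beta'$. If $\beta'\in M(T')$, then $T'$ contains both paths by (1), so $w_1$ and $w_2$ both miss $\beta'$, a contradiction. Thus

(2) $\beta'\notin M(T')$ and $w_1,w_2\notin T'$.

So each $W_i$ has an edge in $\partial T'$, and this edge lies on $Q$ by (1). One of these two edges is not $f$. Therefore the last vertex $v'$ of $Q$ in $T'$ differs from $v$, and so $v'\notin T$. The end of $Q$ other than $v$ misses $\gamma$ or $\beta'$, so it is outside $T'$. Hence the part of $Q$ from $v'$ onward is a $(\gamma,\beta')$-exit of $T'$. Since $M(v')\cap A'=\emptyset$, the data $T',v',\beta',A'$ form a counterexample with $|T'(v')|>|T(v)|$, a contradiction. \qed

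\begin{lemma}\label{seal}
In a stage with $U\ne\emptyset$, the closure of $B$ is sealed under every member of $\C$.
\end{lemma}

{\bf Proof}. We first show that

(1) for any choice of gates, if $T$ is a full tree and $\alpha$ is usable at $T$, then only one $(\alpha,\beta)$-path meets $T$, for each $\beta\ne\alpha$.

Otherwise $T$ has two $(\alpha,\beta)$-exits, as it is elementary by Lemma \ref{tree}. By (S4), some $\gamma\in M(U)$ is not a gate. After an interchange outside $T$ we may assume $\alpha=\gamma$.

Suppose $\beta\in M(T)$. As $\beta$ occurs on $\partial T$, it is a gate, so $\beta\in M(U)$. Since $U$ is sealed, an exit starts at some $v\notin U$. Interchange $\gamma$ and a color of $M(v)$ outside $T$, and recolor this exit. Then $v$ misses $\beta$, so $T(v)$ contradicts Lemma \ref{tree}.

Suppose $\beta\notin M(T)$. Since $U$ is sealed, the two exits do not both start in $U$. So one starts at a vertex $v\notin U$ and the other starts in $T(v)$. Taking them as $W_1$ and $W_2$, with $A=\{\gamma\}$, contradicts Lemma \ref{two}. This proves (1).

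Now fix $\varphi\in\C$. If $B$ is closed, let $X=B$. Otherwise let $X$ arise from $B$ by adding the outer end of an edge $f\in\partial B$ with color in $M(B)$. Given $\alpha\in M(X)$, by (S4) we can choose the gates to avoid $\alpha$ and the color of $f$. Then $X$ is a tree, and we apply Lemma \ref{tree} and (1) to a full tree containing it. Hence

(2) $X$ is sealed.

If $X=B$, we are done. Otherwise let $\C'$ consist of the members of $\C$ that agree with $\varphi$ on $f$ and on the missing colors of each vertex of $X$. Then (2) holds under all of them. We claim that $(X,\emptyset,D-M(X),\emptyset,\C')$ is a stage. Only (S3) needs checking. A path with no end in $X$ and with a color in $M(X)$ avoids $X$ by (2), so (S2) applies to it. If both its colors lie outside $M(X)\cup D$, then (S3) for $\C$ applies, and $f$ keeps its color. The lemma follows by induction on $|V-U|$. \qed

\section{Dense Sets}

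{\bf Proof of Theorem \ref{main}.} If (ii) holds, then in every $k$-coloring each color occurs on exactly $(|U|-1)/2$ edges of $E(U)$. So $U$ is elementary and (i) fails.

Suppose for a contradiction that both statements fail. Let $\K$ be the family of colorings obtainable from the given one by Kempe changes. Let $T\supseteq\{x,y\}$ be elementary and closed under some $k$-coloring. Each color of $M(T)$ matches all but one vertex of $T$, so $|T|$ is odd. Every other color occurs an odd number of times on $\partial T$. If each occurred once, (ii) would hold. Hence

(1) for every such $T$, some color $\delta\notin M(T)$ occurs at least three times on $\partial T$.

We shall construct ever larger sets of this kind. At step $i$ we have sets $U_i,Y_i,D_i$, a family $\C_i\subseteq\K$ satisfying (S2), and a coloring $\varphi_i\in\C_i$. We write $S_i$ for the closure of $B_i=U_i\cup Y_i$ under $\varphi_i$, regarded as a fixed tree without gates. Let $\D_i$ consist of the members of $\C_i$ that agree with $\varphi_i$ on the missing colors of each vertex of $S_i$ and, for each $\alpha\in M(S_i)$, on the set of $\alpha$-edges having an end in $S_i$. We require that

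(2) the closure of $B_i$ is elementary under every member of $\C_i$;

(3) $S_i$ is sealed under every member of $\D_i$;

(4) $\D_i$ is closed under recoloring a chain that avoids $S_i$, or a path whose two colors lie outside $M(S_i)\cup D_i$;

(5) $|S_i|\ge 2i+5$ and $|D_i|\le i$.

\vskip 2mm
{\bf Claim 1}. Step $0$ can be carried out with $D_0=\emptyset$ and $U_0\subseteq\{x,y\}\subseteq B_0$.
\vskip 2mm

If $x$ or $y$ misses two colors, take $U_0=\emptyset$, $Y_0=\{x,y\}$ and $\C_0=\K$. Otherwise each member of $\K$ has $M(x)=\{a\}$ and $M(y)=\{b\}$ for some colors $a,b$, and has an $(a,b)$-path from $x$ to $y$.

Suppose that this path always has the form $x,z,y$. No Kempe change alters the vertex $z$. This is clear for a change in the colors $a,b$. A change not involving $a$ keeps $a$ missing at $x$ and keeps it on $zy$, and symmetrically for $b$. As $z$ misses neither $a$ nor $b$, the set $\{x,y,z\}$ is elementary throughout $\K$. Take $U_0=\emptyset$, $Y_0=\{x,y,z\}$ and $\C_0=\K$. In both situations so far, (2) follows from Lemma \ref{tree}.

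In the remaining situation, some member of $\K$ has a longer path $x,z,\ldots,z',y$. Take $U_0=\{x,y\}$ and $Y_0=\{z,z'\}$. Let $\C_0$ consist of the members of $\K$ that agree with this one on $M(x)$, $M(y)$ and the two end edges of the path. Then (2) follows from Lemma \ref{start}, and each closure has at least five vertices.

In all situations (S2) and (4) are clear. Choose $\varphi_0$ with $|S_0|$ maximum. Let $\pi$ be missing at a last vertex of $S_0$, so that $\pi$ occurs on no edge of this tree; in the third situation $\pi\ne a,b$. Suppose that two $(\alpha,\beta)$-paths meet $S_0$ under a member of $\D_0$, where $\alpha\in M(S_0)$. Then there are two exits, and $\beta\notin M(S_0)$. Interchange $\alpha$ and $\pi$ outside $S_0$. One of the exits now lies on a $(\pi,\beta)$-path with no end in $S_0$. Recoloring that path keeps the tree and puts $\pi$ on $\partial S_0$, contrary to the choice of $\varphi_0$. This proves (3).

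Finally suppose $|S_0|=3$, so that $\C_0=\K$. Take $\delta$ as in (1) and $\alpha\in M(S_0)$. There is an $(\alpha,\delta)$-exit, starting at $t$, say. After an interchange outside $S_0$ we may assume $\alpha\in M(t)$. The other two vertices of $S_0$ are joined by an $\alpha$-edge and lie on a different $(\alpha,\delta)$-chain. Recolor that chain. This puts $\alpha$ on $\partial S_0$ and changes only one edge of $E(S_0)$. The third vertex of $S_0$ was joined to $x$ by a color of $M(y)$ and to $y$ by a color of $M(x)$, so it stays in the closure. Thus the closure grows, a contradiction. So (5) holds and the claim is justified.

\vskip 2mm
Suppose that steps $0,\ldots,i$ have been carried out, with $U_{l+1}=S_l$ and $\C_{l+1}\subseteq\D_l$ for $l<i$. Put $S=S_i$. Order its vertices as they were added, beginning with $x,y$ and ordering each $Y_l$ arbitrarily otherwise. Take $\delta$ as in (1) under $\varphi_i$. Let $\D$ consist of the members of $\D_i$ that have the same $\delta$-edges in $\partial S$ as $\varphi_i$, and set
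\[U_{i+1}=S,\qquad D_{i+1}=(D_i-M(S))\cup\{\delta\}.\]
By (5), $|M(S)|\ge 2|D_{i+1}|+3$. By (3) and (4),

(6) $\D$ is closed under recoloring a chain that avoids $S$, and under recoloring an $(\alpha,\beta)$-path with no end in $S$ if $\alpha\in M(S)$ or $\alpha,\beta\notin D_{i+1}$.

Let $v$ be the last vertex of $S$ incident with a $\delta$-edge $f\in\partial S$, and let $z$ be the other end of $f$. We define a stage by considering two cases.

{\bf Case 1.} Under no member of $\D$ does $z$ miss a color of $M(S)$.

Take $Y_{i+1}=\{z\}$, $Z=\emptyset$ and $\C_{i+1}=\D$. By (3) and (6), this is a stage.

{\bf Case 2.} Under some $\psi\in\D$, the vertex $z$ misses a color $\alpha_0\in M(S)$.

Then $f$ is an $(\alpha_0,\delta)$-exit under $\psi$, and by (3) it is the only one. So every other $\delta$-edge of $\partial S$ lies on an {\em ear}, by which we mean a path colored with $\alpha_0$ and $\delta$ that has both ends in $S$ and a nonempty interior outside $S$. Let $Y_{i+1}$ be the set of interior vertices of all ears, let $Z=\{\alpha_0\}$, and let $\C_{i+1}$ consist of the members of $\D$ that agree with $\psi$ on the ears. Under each of them $f$ begins an $(\alpha_0,\delta)$-exit $P$, which is disjoint from the ears.

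\vskip 2mm
{\bf Claim 2}. Let $\alpha\in M(S)-\{\alpha_0\}$ and $\beta\in\{\alpha_0,\delta\}$. Under a member of $\C_{i+1}$, no $(\alpha,\beta)$-path $R$ that avoids $S$ meets an ear.
\vskip 2mm

Assume the contrary. Follow an ear from one of its ends to its first vertex $r$ on $R$. If $R$ avoids $P$, continue along $R$ to an end, call the resulting path $W_1$, and put $W_2=P$. Otherwise follow $P$ from $v$ to its first vertex $p$ on $R$. Since $p\ne r$, we can continue from $r$ and $p$ along disjoint parts of $R$ to its two ends, obtaining $W_1$ and $W_2$. In either case $W_1$ and $W_2$ are edge-disjoint and use only $\alpha,\alpha_0,\delta$. They end at distinct vertices outside $S$, each missing one of these colors.

By (1), at least two vertices precede $v$. So $v\in S_l-U_l$ for some $l\le i$, and $|S_l(v)|\ge3$. By the choice of $v$, both paths start in $S_l(v)$. Take distinct colors $\gamma,\gamma'\in M(S_l(v)-\{v\})$. By interchanging colors of $M(S)$ outside $S$, turn $\alpha_0$ into $\gamma$ and $\alpha$ into $\gamma'$ there. The new coloring lies in $\D\subseteq\D_l$, so $S_l$ is a full tree without gates under it. In view of (2), this contradicts Lemma \ref{two} at step $l$, with $T=S_l$, $A=\{\gamma,\gamma'\}$, and $\delta$ in the role of $\beta$. Claim 2 is proved.

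\vskip 2mm
Condition (S2) is clear, and (S3) follows from (3), (6) and Claim 2. To verify (S1), note first that no vertex of $Y_{i+1}$ misses $\alpha_0$ or $\delta$. Nor does it miss another color $\alpha\in M(S)$, since its $(\alpha,\alpha_0)$-path would avoid $S$ by (3) and violate Claim 2. Suppose that two vertices of $Y_{i+1}$ miss a color $\beta$, and take $\alpha\in M(S)-\{\alpha_0\}$. The $(\alpha,\beta)$-path from one of them has no end in $S$. Recoloring it by (S3) makes that vertex miss $\alpha$, which we have just excluded. So we have a stage in Case 2 as well.

In both cases choose any $\varphi_{i+1}\in\C_{i+1}$. For step $i+1$, statements (2) and (3) follow from Lemma \ref{seal}, and (4) follows from (S2) and (S3). Since $S_{i+1}$ properly contains $S_i$ and both sets are odd, (5) holds too. So the construction never stops, which is impossible in a finite multigraph. \qed

\section{Implications}

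Both remaining theorems rest on the following observation.

(1) Let $e$ be an edge of a multigraph $H$, and let $k\ge\max\{\Delta(H-e)+1,\Gamma(H)\}$. Then Kempe changes transform any $k$-coloring of $H-e$ into one that extends to $H$.

Indeed, apply Theorem \ref{main} to $H-e$ and the ends of $e$. A set $U$ as in (ii) would span more than $k(|U|-1)/2$ edges of $H$, so (i) holds.

We also use Vizing's fan inequality (see \cite[Theorem 2.1]{SSTF}). Let $k\ge\Delta(H)$, and let $e$ be an edge incident with a vertex $v$ such that $H-e$ has a $k$-coloring but $H$ has none. Then some set $N$ of neighbors of $v$ satisfies
\[\sum_{u\in N}\big(d_H(u)+\mu_H(u,v)-k\big)\ge2,\]
where $d_H(u)$ is the degree of $u$ and $\mu_H(u,v)$ is the number of edges joining $u$ and $v$.

\vskip 2mm
{\bf Proof of Theorem \ref{exact}.} Suppose not, and let $H$ be a minimal subgraph of $G$ with no $k$-coloring. Let $Q$ be the set of vertices of degree $k$ in $H$. Then $H$ contains every edge of $G$ incident with $Q$. Let $X$ be the set of vertices of $Q$ incident with parallel edges. By hypothesis, the simple graph underlying $H[Q]$ is a forest, and $X$ is empty, a single vertex, or an adjacent pair.

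If $Q=X$, then some edge $e$ of $H$ satisfies $\Delta(H-e)<k$, and (1) gives a $k$-coloring of $H$, a contradiction. If $Q\ne X$, then some $v\in Q-X$ has at most one neighbor in $Q$. In the fan inequality at $v$, at most one term equals $1$ and no other term is positive, again a contradiction. \qed

\vskip 2mm
{\bf Proof of Theorem \ref{viz}.} Consider a $(k+1)$-coloring of $G$ with $k\ge\chi'(G)$. It suffices to eliminate one color. Let $e_1,\ldots,e_t=e$ be the edges having the same color as $e$, and let $H_i=G-\{e_{i+1},\ldots,e_t\}$. Then $\Gamma(H_i)\le k$ and $\Delta(H_i-e_i)\le\Delta(G-e)<k$.

For $i=1,\ldots,t$ in turn, apply (1) to $H_i$ and $e_i$, using the other $k$ colors. These changes are Kempe changes of $G$, and they make the ends of $e_i$ miss a common color. Giving $e_i$ that color is one more Kempe change. After step $t$, the original color of $e$ has disappeared. \qed

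\end{document}
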